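# Planted Clique in Data Streams: Tight Memory Bounds up to the Square-Root Threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a factor $n^{o(1)}$, the memory needed to detect a planted $k$-clique in a stream for every $k\le n^{1/2-\Omega(1)}$. Any algorithm making $n^{o(1)}$ passes needs $n^{2-o(1)}/k^2$ bits, even if each vertex arrives together with its edges to earlier vertices. This matches random subsampling and improves the bound of order $n^2/k^4$ due to Rashtchian, Woodruff, Ye and Zhu. Since counting edges succeeds for $k\ge C\sqrt n$, the required memory falls from superlinear to logarithmic at the conjectured computational threshold. We also obtain a tight memory-sample threshold for planted bicliques, and nearly tight bounds for approximating the maximum clique in vertex-arrival streams. All lower bounds are unconditional.

## 1. Introduction

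The planted clique problem asks us to distinguish $G(n,1/2)$ from $G(n,1/2,k)$, in which a uniformly random set of $k$ vertices is made into a clique. Detection is statistically possible once $k$ is a large multiple of $\log n$, but it is believed to take superpolynomial time for $k\le n^{1/2-\varepsilon}$. One would like to prove that this threshold is real for a resource that we can analyze, such as memory.

Rashtchian, Woodruff, Ye and Zhu [RWYZ21] approached this question through communication complexity. Their results imply that a $p$-pass algorithm needs $\widetilde\Omega(n^2/(pk^4))$ bits when edges arrive in an adversarial order. Garg, Hastings, Pabbaraju and Sharan [GHPS26] proved the same bound for bicliques with vertex arrivals. The best upper bound is $\widetilde O(n^2/k^2)$, and both papers leave the gap open.

The two bounds describe different behavior near $\sqrt n$. If $n^2/k^4$ were correct, tiny memory would suffice just below the threshold. If $n^2/k^2$ is correct, the problem needs more than linear memory until the threshold and then suddenly becomes easy. We prove that the second picture holds.

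### 1.1 Our Results

**Theorem 1.1.** *Fix $\varepsilon>0$ and let $k\le n^{1/2-\varepsilon}$. Every vertex-arrival streaming algorithm with at most $n^{\varepsilon/200}$ passes and at most $n^{2-\varepsilon}/k^2$ bits of memory distinguishes $G(n,1/2)$ from $G(n,1/2,k)$ with advantage $O(n^{-\varepsilon/200})$.*

The algorithm may use unlimited time. The theorem also applies to worst-case edge orders, since vertex arrival is one such order. We derive the following consequences in Section 6.

- **Semi-streaming.** Memory $n\cdot\mathrm{polylog}(n)$ and $n^{o(1)}$ passes do not suffice to detect a clique of size $n^{1/2-\varepsilon}$.
- **Memory versus samples.** Detecting a planted $k$-biclique from samples in $\{0,1\}^N$, with $k\le N^{1/2-\Omega(1)}$, needs either $(N/k)^{2-o(1)}$ bits or $(N/k)^{2-o(1)}$ samples. Both exponents are optimal.
- **Approximation.** For $\alpha\le n^{1/2-\Omega(1)}$, an $\alpha$-approximation to the clique or independence number needs $n^{2-o(1)}/\alpha^2$ bits in vertex-arrival streams.

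| Problem | Earlier lower bound | This paper | Upper bound |
|---|---|---|---|
| Planted clique | $n^2/k^4$, edge arrival [RWYZ21] | $n^2/k^2$ | $n^2/k^2$ [RS19] |
| Planted biclique, $m$ samples | $N^3/(mk^4)$ [GHPS26] | $N^2/k^2$ for $m\le (N/k)^{2-\Omega(1)}$ | $N^2/k^2$ |
| $\alpha$-approximation | $n^2/\alpha^5$, one pass [Sun24] | $n^2/\alpha^2$ | $n^2/\alpha^2$ [HSSW12] |

*Table 1. Memory with subpolynomially many passes, suppressing subpolynomial factors.*

### 1.2 Technical Overview

The reduction in [RWYZ21] announces $n^2/k^2$ possible locations for the clique. That promise problem can be solved with $\widetilde O(n^2/k^4)$ bits, so we must leave the location fully hidden. We then cannot claim that the algorithm learns little about it. The degrees alone carry about $k^3/n$ bits of information on the clique, which is large once $k\gg n^{1/3}$. We show instead that the algorithm's knowledge is dominated by a mixture of product measures, in each of which all but a few vertices have probability $O(k/n)$.

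**Centering.** We write each edge as an OR of independent bits and reveal some of them for free. The revealed bits carry the degree signal and leave a product posterior. A constant number of repetitions makes the remaining signal have mean zero under that posterior. This step contracts because $k^2\ll n$.

**Witnesses.** In a centered instance, a vertex whose adjacency list contributes $c$ bits to the memory should contribute about $ck/n$ to the log-likelihood, if it lies in the clique. The total is then about $sk^2/n^2$ for memory $s$. This estimate fails when the algorithm happens to concentrate on a few clique vertices. We prove that every such failure has a bounded-size *witness*, and that witnesses are unlikely.

**Induction on the length of the stream.** The witness argument needs the domination that we are trying to prove. To break the circle, we cut the stream into $n^{\beta}$ pieces and apply the argument to each piece. When a piece has a witness, we reveal its vertices and center again. With overwhelming probability this happens only a constant number of times, which gives domination for the whole stream. The induction has constant depth.

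### 1.3 Related Work

The closest results are [RWYZ21, GHPS26]. Feldman et al. [FGR+17] introduced the distributional biclique problem and proved statistical query lower bounds at the same scale $N^2/k^2$. Chen and Grossman [CG19] studied planted cliques in the broadcast congested clique. Approximation lower bounds for vertex arrivals were proved in [CDK19] and improved in [Sun24].

Several of our tools have precedents. Measuring information about an input conditionally on the preceding memory state comes from [BGW20, BGL+24]. Our change of measure is a discrete form of the Föllmer drift (see [Leh13]). The centering iteration is modeled on message passing [DM15], and splitting edges into independent copies appears in average-case reductions [BBH18]. Our polynomial concentration argument follows the pattern of Kim and Vu [KV00].

## 2. Preliminaries

### 2.1 Problems and Models

Vertices arrive in the order $1,\dots,n$ in each of $p$ passes. *Row $j$* is the adjacency vector of $j$ to $[j-1]$. The algorithm keeps $s$ bits between rows and is otherwise unrestricted. By averaging, we may assume that it is deterministic.

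We first let each vertex join the clique independently with probability $\rho$. We write $u\in\{0,1\}^n$ for the indicator of the clique and $u_S=\prod_{i\in S}u_i$. Fix a constant $\beta>0$, put $B=\lceil n^\beta\rceil$, and assume throughout that

$$\rho\ge 1/n,\qquad p\le B,\qquad (ps+n)\rho^2\le B^{-100}. \tag{2.1}$$

Constants may depend on $\beta$ and on other named constants. We take $n$ large, so every polylogarithmic quantity is below $B$. *Negligible* means smaller than every inverse polynomial in $n$. Logarithms are natural, and $\log_+=\max(\log,0)$. For measures $P,R$, we say that $P\le R$ *up to mass $\delta$* if $\sum(P-R)_+\le\delta$.

### 2.2 Algorithms for Detecting

For $k\ge C\log n$, one can store the subgraph on $O((n/k)\log n)$ vertices and search it for a large clique [RS19]. This takes one pass and $\widetilde O(n^2/k^2)$ bits. For $k\ge C\sqrt n$, counting edges takes $O(\log n)$ bits.

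### 2.3 Probability Preliminaries

**Fact 2.1** ([Rio09]). *If $r\ge2$ and $\mathbb E[Y\mid X]=0$, then $\|X+Y\|_r^2\le\|X\|_r^2+(r-1)\|Y\|_r^2$.*

**Lemma 2.2.**

*(a) Let $r=\lceil\log^2n\rceil$. Suppose $f_1,\dots,f_N$ are independent with mean one, $\|f_i-1\|_r\le\delta$, and $rN\delta^2\le1$. Then $\|\prod_if_i-1\|_r\le\sqrt{3rN}\,\delta$. Hence $|\prod_if_i-1|=O(\delta\sqrt N\log n)$ except with negligible probability, also under any density of bounded $L^2$ norm.*

*(b) Let $Q$ be the law of independent mean-zero variables $x_i\in[-2,2]$. Let $\mu\le e^cQ$ be a probability measure, with $c\ge1$, and put $\hat\mu(T)=\mathbb E_\mu\prod_{i\in T}x_i$. Then $\sum_{|T|=d}\hat\mu(T)^2\le e^2(4c)^d$.*

*Proof.* (a) By Fact 2.1, each partial product has squared norm at most $(1+r\delta^2)^N\le3$. Apply the fact again to the partial products minus one. The last claim follows from the Markov and Cauchy–Schwarz inequalities.

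(b) This is the usual level-$d$ argument [OD14]. Let $f=\sum_{|T|=d}\hat\mu(T)\prod_{i\in T}x_i$. Induction on $d$ with Fact 2.1 gives $\|f\|_{1+c}^2\le(4c)^d\sum\hat\mu(T)^2$. Hölder's inequality gives $\sum\hat\mu(T)^2=\mathbb E_\mu f\le e\|f\|_{1+c}$. ∎

The next fact follows from $e^{x-x^2/2}\le1+x+x^2/2$; see also [BT19].

**Fact 2.3.** *For martingale differences $X_i$ and real $\lambda$,*
$$\mathbb E\exp\sum_i\Big(\lambda X_i-\tfrac{\lambda^2}{2}\big(X_i^2+\mathbb E[X_i^2\mid\text{past}]\big)\Big)\le1 .$$

## 3. Weighted Instances and Centering

We need a class of problems that is closed under revealing information.

**Definition 3.1.** An *instance* on the rows $I=(t_0,t_1]$ consists of a product prior $\pi$ for $u$ and a set of pairs $e=\{i,j\}$ with $i<j$ and $j\in I$. Each pair has a base probability $\theta_e$ and offsets $a_{e,i},a_{e,j}$. Put $y_{e,i}=1$ if $u_i=1$, and $y_{e,i}=-a_{e,i}$ otherwise.

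- Under the *null law* $Q$, each pair is absent independently with probability $\theta_e$.
- Under the *planted law* $P$, we draw $u\sim\pi$, and each pair is absent independently with probability $\theta_e(1-y_{e,i}y_{e,j})$.

Encode a pair by $x_e=-1$ if it is absent and $x_e=\theta_e/(1-\theta_e)$ if it is present. Put $x_e=0$ for pairs outside the instance. Then $\mathbb E_Qx_e=0$, and given $u$ the planted density is $\prod_e(1+y_{e,i}y_{e,j}x_e)$. Planted clique is the case $\theta_e=1/2$ with zero offsets.

A product measure is *$K$-simple* if at most $K$ vertices are *fixed*, to zero or one, and every other vertex has odds $o_i=\Pr[u_i=1]/\Pr[u_i=0]\le K\rho$. An instance is *$K$-bounded* if its prior is $K$-simple, its offsets lie in $[0,K\rho]$, and $\frac12\le\theta_e\le\frac12+K/\log n$. In particular $|x_e|\le2$, and both values of a pair have null probability at least $1/3$.

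An instance is *centered* if no pair touches a fixed vertex and $a_{e,i}=o_i$ for all $e\ni i$. We then write $y_i$ for $y_{e,i}$, and $\mathbb E_\pi y_i=0$.

A *program* on $I$ makes at most $p$ passes over its rows with $s$ bits. The initial state of a pass may be any function of the final states of earlier passes. Let $M_t$ be the tuple of states after row $t$ in all passes. For a set $\tau$ of *cuts*, let $M_\tau$ list the tuples at $\tau\cup\{t_0,t_1\}$. We use two standard properties.

- **Product structure.** Specifying $M_\tau$ imposes a separate condition on each interval between consecutive cuts. Its rows must carry the entering tuple to the leaving tuple.
- **Restriction.** If we fix all rows outside a subinterval, we get a program on that subinterval.

**Lemma 3.2 (Exposure).** *Fix constants $K,E$. For every $K$-bounded instance there is a randomized operation producing advice $g$ and the data $x'$ of a residual instance on the same rows. Each $x_e$ is a function of $g$ and $x'_e$. Given $g$, the residual data have their planted or null law, and the residual prior is the posterior $\pi^g$. Outside a failure event that depends on $g$ and has negligible probability, the following hold.*

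1. *$\pi(u)P(g\mid u)\le3^f(1+B^{-30})\,Q(g)\,\pi^g(u)$, where $f$ counts pairs with both ends fixed.*
2. *The odds of $i$ grow by a factor at most $4^{f_i}(1+B^{-30})$, where $f_i$ counts pairs joining $i$ to a fixed vertex. Each $\theta_e$ grows by $O(1/(B\log n))$.*
3. *The residual instance becomes centered after changing its prior by at most $n^{-E}$ in total variation.*

*Proof.* First reveal and delete all pairs touching fixed vertices. Given $u$, their density is $\lambda_0\prod_i\lambda_i(u_i)$, where $\lambda_0\le3^f$, $\lambda_i(1)\le3^{f_i}$ and $\lambda_i(0)=1+O(\rho)$. So the posterior is a product, with odds multiplied by at most $4^{f_i}$. The marginal density is
$$\lambda_0\prod_i\frac{\lambda_i(0)+o_i\lambda_i(1)}{1+o_i}.$$
Under $Q$, the factors in this product are independent, have mean one, and equal $1+O(\rho)$. By Lemma 2.2(a), their product is at most $1+B^{-40}$ except with negligible probability.

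Next we describe a round that replaces the offsets by the current odds. Let $\Delta=\max|a_{e,i}-o_i|=O(\rho)$ and $\gamma=1/(B\log n)$. Define
$$c_e=\frac{1-a_{e,i}a_{e,j}}{1-o_io_j}=1+O(\rho\Delta),\qquad d_{e,i}=\frac{1+a_{e,j}}{(1+o_j)c_e}=1+O(\Delta).$$
If $y'$ uses the offsets $o_i$, then checking the four values of $(u_i,u_j)$ gives
$$1-y_{e,i}y_{e,j}=(1-y'_iy'_j)\;c_e\;d_{e,i}^{u_i}\;d_{e,j}^{u_j}.$$
Thus $e$ is the OR of a residual pair, with base probability $\theta_e/(1-\gamma)^3$, and three independent bits. These bits are zero with probabilities
$$(1-\gamma)c_e,\qquad(1-\gamma)d_{e,i}^{u_i},\qquad(1-\gamma)d_{e,j}^{u_j}.$$
Under $Q$ each is zero with probability $1-\gamma$. Sample this decomposition conditionally on the given data and on $u$, and reveal the three bits.

The revealed bits have density $\lambda_0\prod_i\lambda_i^{u_i}$, where the $\lambda$'s are independent under $Q$. Here $\lambda_i$ is a product of at most $n$ factors $1+O(\Delta/\gamma)$, and $\lambda_0$ is a product of at most $n^2$ factors $1+O(\rho\Delta/\gamma)$. The new odds are $o_i\lambda_i$, and the marginal density is $\lambda_0\prod_i(1+o_i\lambda_i)/(1+o_i)$.

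Apply Lemma 2.2(a), first to each $\lambda$ and then to this product. Except with negligible probability, the marginal density is at most $1+B^{-40}$ and
$$|\lambda_i-1|\le B^2\sqrt n\,\Delta\le B^{-47}\quad\text{for all }i.$$
The new gap between offsets and odds is therefore $O(\rho)B^2\sqrt n\,\Delta\le\Delta/B$. After a constant number of rounds it is at most $n^{-E-1}$, which gives item 3. ∎

## 4. Witnesses for Centered Instances

The following property will be proved by induction on $\ell$.

**Property $\mathcal D(\ell)$.** For all constants $K,E$ there is a constant $K'$ with the following property. For every $K$-bounded instance on at most $B^\ell$ rows, every program, and every set $\tau$ of at most $K$ cuts,
$$P(u,M_\tau)\le K'\,Q(M_\tau)\,\nu_{M_\tau}(u)\quad\text{up to mass }n^{-E},$$
where each $\nu_{M_\tau}$ is a probability mixture of $K'$-simple measures.

Fixing a bounded set $S$ of vertices to one preserves boundedness. So $\mathcal D(\ell)$ implies, for $F\ge0$ and bounded sets $S$ of unfixed vertices,
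$$\mathbb E_P[u_SF(M_\tau)]\le O(\rho^{|S|})\big(\mathbb E_QF+n^{-E}\max F\big). \tag{4.1}$$

In this section we assume $\mathcal D(\ell)$ and consider a centered $K$-bounded instance on at most $B^\ell$ rows. No pair touches a fixed vertex, so we may give these vertices odds zero and discard all monomials containing them.

### 4.1 A Change of Measure

Let $T_{t',t}(M,M')$ be the null probability that the rows in $(t',t]$ carry $M$ to $M'$. For $t_0<j\le t\le t_1$, define
$$f_j^t(x)=\frac{T_{j,t}(M_j(x),M_t)}{T_{j-1,t}(M_{j-1},M_t)},$$
where $M_j(x)$ is obtained from $M_{j-1}$ by reading $x$ as row $j$. By the product structure, this is the null conditional density of row $j$ given $M_{\{j-1,t\}}$.

Give the actual row $x_j$ the label $h=\lceil\log_+f_j^t(x_j)\rceil\le2n$, and let $q(h)$ be the null conditional probability of that label. The *view* is $Z=(M_{\{j-1,t\}},h)$, which is a function of $M_{\{j-1,j,t\}}$. Let $\mu$ be the null law of row $j$ given $Z$. Then $\mu\le e^cQ$, where
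$$c=1+h+\log(1/q(h)).$$
Always $1\le c\le n^2$. Put $\omega=\rho c$. We attach the indices $j,t$ to these quantities when needed.

**Lemma 4.1.** *Except with negligible $Q$-probability, all $c_j^t\le3n$, and $\sum_j\rho\,\omega_j^t\le B^{-99}$ for every $t$.*

*Proof.* The product $\prod_jf_j^t(x_j)$ telescopes to $1/T_{t_0,t}(M_{t_0},M_t)$. There are at most $4^{ps}$ pairs of tuples, so its logarithm is at most $2ps+\log^2n$ except with negligible probability. With the same proviso, every $f_j^t(x_j)$ and every $q(h)$ is at least $e^{-\log^2n}$. Hence $c_j^t\le 3n$ and $\sum_jc_j^t\le(ps+n)\log^3n$. Now use (2.1). ∎

Define
$$\phi_j(x)=\prod_{i<j}(1+y_iy_jx_i),\qquad\zeta_j^t=\mathbb E_\mu\phi_j,\qquad G(t',t)=\sum_{t'<j\le t}\log\zeta_j^t .$$
Since $Q(x_j)f_j^t(x_j)=q(h_j)\mu_j(x_j)$, telescoping gives
$$P\big((x_j)_{t'<j\le t}\mid u\big)=T_{t',t}(M_{t'},M_t)\;e^{G(t',t)}\prod_{t'<j\le t}q(h_j)\frac{\mu_j(x_j)\phi_j(x_j)}{\zeta_j^t}. \tag{4.2}$$
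Each factor in the last product is a probability kernel for $(h_j,x_j)$. If $\zeta_j^t=0$, we use $\mu_j$ in place of the fraction.

Call $I$ *quiet* if $G(t_0,t_1)\le1/B$. Summing (4.2) shows that, for every $u,M,M'$,
$$P(\text{the rows carry }M\text{ to }M'\text{ and }I\text{ is quiet}\mid u)\le e^{1/B}\,T_{t_0,t_1}(M,M'). \tag{4.3}$$

The main result of this section is the following.

**Lemma 4.2 (Witnesses).** *Assume $\mathcal D(\ell)$ and fix $K,E$. There are functions $w_{\tau,S}(M_\tau)\in[0,n^{O(1)}]$, indexed by sets $\tau$ of cuts and $S$ of unfixed vertices, both of size $O(1)$, such that:*

1. *$\sum_{\tau,S}\rho^{|S|}w_{\tau,S}\le B^{-60}$, except with negligible $Q$-probability;*
2. *except with $P$-probability $n^{-E}$, either $I$ is quiet or $\sum_{\tau,S}u_Sw_{\tau,S}\ge1$.*

*The functions $w_{\tau,S}$ and $G$ do not depend on the rule that chooses the initial states.*

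We need two more consequences of (4.2). Put $G^*(t)=\max_{t_0\le t'\le t}G(t',t)\ge0$ and $\Gamma=G^*(t_1)$, and let
$$L_j^t=\frac{P(u,Z)}{\pi(u)Q(Z)}.$$
Expand $\zeta=\sum_dy_j^d\zeta_d$, where $\zeta_d=\sum_{|T|=d}\hat\mu(T)\prod_{i\in T}y_i$. Let $\alpha_j^t$ be $\zeta_1$ clipped to $[-1,1]$.

**Lemma 4.3.** *Except with negligible $P$-probability, for all $j\le t$ and $t'<t$,*
$$\log L_j^t\le G^*(j-1)+G^*(t)+\Gamma+\log^2n, \tag{4.4}$$
$$\sum_{t'<j\le t}y_j\alpha_j^t\le\frac{G^*(t)+\Gamma+\log^2n}{B^3}+O(B^3)\sum_{t'<j\le t}(u_j+\rho)(\alpha_j^t)^2. \tag{4.5}$$

*Proof.* Given cuts $\tau$, define a law $F$ as follows. Draw $M_\tau$ from $Q$, and draw the coordinates of $u$ outside $I$ from $\pi$. For each row $j$ in order, use the next cut as $t$. Draw $h_j$ from $q$, then $u_j$ from $\pi$, and then $x_j$ from $\mu_j\phi_j/\zeta_j^t$. By (4.2), $P=e^{G_\tau}F$, where $G_\tau$ is the sum of $G$ over the intervals between cuts.

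For $\tau=\{j-1,t\}$, the marginal of $(u,Z)$ under $F$ is $\pi\otimes Q$. Therefore
$$P(\log L>G_\tau+\log^2n)\le e^{-\log^2n}\,\mathbb E_FL=e^{-\log^2n},$$
which gives (4.4).

For $\tau=\{t\}$, the terms $y_j\alpha_j^t$ are martingale differences under $F$, because $\alpha_j^t$ is determined before $u_j$ is drawn. Also $y_j^2+\mathbb Ey_j^2=O(u_j+\rho)$. Let $W$ be the exponential in Fact 2.3 with $\lambda=B^3$. Then $\mathbb E_P[e^{-G_\tau}W]\le1$, and Markov's inequality gives (4.5). ∎

### 4.2 The Contribution of One Row

The *size* of a polynomial in $u$ with nonnegative coefficients is its value at $u=(\rho,\dots,\rho)$. Put $\bar\omega=\min(\omega,B^{-10})$.

**Lemma 4.4.** *Fix $E$ and $j\le t$. There is a multilinear polynomial $R$ in $u_1,\dots,u_{j-1}$, of bounded degree and size $O(\omega)$, whose coefficients are nonnegative functions of the view, with the following property. Except with $P$-probability $n^{-E}$, both $\log\zeta-y_j\alpha$ and $(u_j+\rho)\alpha^2$ are at most*
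$$B^4(u_j+\rho)\big[\bar\omega(1+\log_+L)+B^{10}\omega+R\big].$$

*Proof.* By $\mathcal D(\ell)$, we have $P(u,Z)\le K'Q(Z)\nu_Z(u)$ up to mass $n^{-E-1}$. By Lemma 4.1, we may then assume $c\le3n$. Split $\nu_Z$ into mixtures $\nu_A$ according to the set $A$ of vertices fixed to one. There are polynomially many sets $A$. So, by the definition of $L$, except with negligible $P$-probability,
$$\nu_A(u)\le e^{\log^2n}L\,\pi(u)\quad\text{for all }A. \tag{4.6}$$
It now suffices to bound failure probabilities under each $\nu_A$, with $Z$ fixed. Below, $\Lambda$ denotes a polylogarithmic factor.

*Step 1: the drift.* Reveal the coordinates in increasing order. For $i\notin A$, the conditional probability $\gamma_i$ of $u_i=1$ is $O(\rho)$, since $\nu_A$ is a mixture of simple measures. Let $m_i=\pi(u_i=1)$ and
$$\delta_i=\mathbb E[y_i\mid u_{<i}]=(1+o_i)(\gamma_i-m_i),\qquad\kappa=1+\rho^{-1}\sum_{i\notin A}\delta_i^2 .$$
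Then $\kappa=O(n\rho)$. The Hellinger affinity of the Bernoulli laws with means $\gamma_i$ and $m_i$ is at most $\exp(-(\sqrt{\gamma_i}-\sqrt{m_i})^2/2)$. Multiplying over the coordinates gives
$$\mathbb E_{\nu_A}\Big[\sqrt{\pi(u)/\nu_A(u)}\,\exp\Big(\tfrac12\sum_{i\notin A}(\sqrt{\gamma_i}-\sqrt{m_i})^2\Big)\Big]\le1 .$$
Also $\delta_i^2=O(\rho)(\sqrt{\gamma_i}-\sqrt{m_i})^2$. By Markov's inequality and (4.6), except with negligible probability,
$$\kappa\le(1+\log_+L)\log^3n. \tag{4.7}$$

*Step 2: low degrees.* Let $b_i$ be polynomially bounded functions of $u_{<i}$. Split $\sum b_iy_i$ into the terms in $A$, the drift $\sum b_i\delta_i$, and a martingale. Use Cauchy–Schwarz on the first two parts. For the third, use Fact 2.3 with a union bound over $\lambda=\pm2^l$, $|l|\le n$. Except with negligible probability,
$$\Big(\sum_ib_iy_i\Big)^2\le\Lambda\Big(\sum_ib_i^2(u_i+\rho\kappa)+2^{-n}\Big).$$
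Group the monomials of $\zeta_d$ by their largest index and apply this inequality repeatedly. For $d$ at most a constant $d_0$, chosen in Step 3, only polynomially many applications are needed. We obtain
$$\zeta_d^2\le\Lambda\sum_{|T|=d}\hat\mu(T)^2\prod_{i\in T}(u_i+\rho\kappa)=\Lambda\sum_{m=0}^d(\omega\kappa)^{d-m}R_{d,m}, \tag{4.8}$$
where
$$R_{d,m}=c^{m-d}\sum_{|S|=m}u_S\sum_{T\supseteq S,\,|T|=d}\hat\mu(T)^2 .$$
We have omitted an exponentially small additive error, which is absorbed by $\rho\omega\ge n^{-2}$. By Lemma 2.2(b), $R_{d,m}$ has size $O(\omega^m)$.

Put $\psi=\min(\omega\kappa,\sqrt{\omega\kappa})$, and note that $\psi\le\bar\omega\kappa+B^{10}\omega$. The case $d=1$ of (4.8) gives
$$\alpha^2+|\zeta_1-\alpha|=\min(\zeta_1^2,|\zeta_1|)\le\Lambda(\psi+R_{1,1}). \tag{4.9}$$

Now let $\sigma\in\{1,-o_j\}$ be a possible value of $y_j$, and put $\omega'=\sigma^2\omega$. We may assume $\sigma\ne0$. Call $\sigma$ *light* if $\omega'\kappa\le B^{-2}$. In that case multiply (4.8) by $\sigma^{2d}$, and bound the square root of each term $X$ by $\omega'\kappa+X/(\omega'\kappa)$. For $d\ge2$, the quotient $X/(\omega'\kappa)$ is

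- $O(\omega'\kappa)$ if $m=0$;
- at most $\sigma^{2m}R_{d,m}$ if $0<m<d$;
- at most $\sigma^{2d}R_{d,d}/\omega'$ if $m=d$.

Therefore
$$\sum_{d=2}^{d_0}|\sigma^d\zeta_d|\le\Lambda(\omega'\kappa+R^{(\sigma)}), \tag{4.10}$$
where $R^{(\sigma)}$ has size $O(\omega')$ and does not depend on $A$. We set $R^{(\sigma)}=0$ unless $0<\omega'\le1$.

*Step 3: high degrees in the light case.* For $\kappa_0\ge1$ and $i\notin A$, let $\tilde y_i=y_i$ as long as $\sum_{i'\le i}\delta_{i'}^2\le\rho\kappa_0$, and let $\tilde y_i=0$ afterwards. This stopping rule is predictable, and $\tilde y=y$ when $\kappa\le\kappa_0$. Separating drift and martingale gives
$$\mathbb E\Big(\sum_ib_i\tilde y_i\Big)^2\le C\rho\kappa_0\,\mathbb E\sum_ib_i^2 .$$
By induction, a multilinear form of degree $d$ in $\tilde y$ has second moment at most $(C\rho\kappa_0)^d$ times the sum of its squared coefficients.

Take $\kappa_0=1/(B^2\omega')$; if this is below one, then $\sigma$ is never light. Consider the monomials of $\zeta$ that use a given subset of $A$ and $d$ further coordinates. By Lemma 2.2(b), their stopped sum has $L^2$ norm at most $n^{O(1)}(4C/B^2)^{d/2}$, where the constants do not depend on $d$. Summing and applying Markov's inequality, we can choose a constant $d_0$ such that, except with probability $n^{-E-1}$,
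$$\Big|\sum_{d>d_0}\sigma^d\zeta_d\Big|\le n^{-2}\quad\text{whenever }\sigma\text{ is light}. \tag{4.11}$$

*Step 4: the remaining case.* The value $\sigma=-o_j$ is always light, since then $\omega'\kappa=O((n\rho^2)^2)$. For $\sigma=1$ we claim that, except with negligible probability,
$$\log\zeta\le5\sqrt{\omega\kappa}+2\log^2n. \tag{4.12}$$

Stop as in Step 3 at a power of two $\kappa_0=O(n\rho)$, and let $\tilde\delta_i$ be the stopped drift. Put $H(x)=\mathbb E_{\nu_A}\prod_{i\notin A}(1+x_i\tilde y_i)$. Let $\nu^x$ be obtained from $\nu_A$ by tilting each conditional law by $(1+x_i\tilde y_i)/(1+x_i\tilde\delta_i)$. Then
$$H(x)=\mathbb E_{\nu^x}\prod_i(1+x_i\tilde\delta_i)\le\mathbb E_{\nu^x}\,e^{\sum_ix_i\tilde\delta_i}.$$
If $x\sim Q$ and $u\sim\nu^x$, then $x_i$ is independent of $(x_{<i},u_{<i})$, which determines $\tilde\delta_i$. Jensen's inequality and Hoeffding's lemma therefore give $\mathbb E_QH^\lambda\le e^{2\lambda^2\rho\kappa_0}$ for $\lambda\ge1$.

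Take $\lambda=\sqrt{c/(\rho\kappa_0)}\ge1$. By Hölder's inequality,
$$\mathbb E_\mu H\le e^{c/\lambda+2\lambda\rho\kappa_0}=e^{3\sqrt{\omega\kappa_0}}.$$
The coordinates in $A$ multiply $\phi_j$ by at most $3^{|A|}$. Markov's inequality and a union bound over $\kappa_0$, used with $\kappa\le\kappa_0\le2\kappa$, prove (4.12).

*Conclusion.* Take $R=R_{1,1}+R^{(1)}+R^{(-o_j)}/\rho$, which has size $O(\omega)$. The bound on $\alpha^2$ follows from (4.9) and (4.7).

If $y_j$ is light, use $\log\zeta\le\zeta-1$ together with (4.9)–(4.11). Here $\omega'\kappa=\psi$ when $u_j=1$. When $u_j=0$, we have $\omega'\kappa=O(\rho\bar\omega\kappa)$, because $\rho\omega\le\bar\omega$.

If $y_j$ is not light, then $u_j=1$, $\psi\ge B^{-2}$ and $\sqrt{\omega\kappa}\le B\psi$. So (4.12) gives $\log\zeta-\alpha\le B^3\psi$.

In both cases (4.7) finishes the proof. ∎

### 4.3 Proof of Lemma 4.2

We first show that, except with $P$-probability $n^{-E-1}$,
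$$\sum_j(u_j+\rho)\bar\omega_j^t\le B^{-9}\quad\text{for all }t. \tag{4.13}$$
Each summand is at most $2B^{-10}$. If (4.13) fails for $t$, then for any constant $m$ the sum of products of $m$ distinct summands, over ordered tuples, is at least $(B^{-9}/2)^m$. Each product involves $O(m)$ cuts. By (4.1), with a sufficiently large error exponent, and by Lemma 4.1, this sum has expectation $O(B^{-99m})$. Markov's inequality with large $m$ proves the claim.

Apply Lemma 4.4 to all $j\le t$, with error exponent $E+3$. Add its bounds to (4.5) to get
$$G^*(t)\le\frac{G^*(t)+\Gamma+\log^2n}{B^3}+B^8\sum_{j\le t}(u_j+\rho)\big[\bar\omega_j^t(1+\log_+L_j^t)+B^{10}\omega_j^t+R_j^t\big].$$
Now substitute (4.4). By (4.13), the total coefficient of $G^*(t)+\Gamma$ on the right is at most $2/B$. Rearranging gives
$$G^*(t)\le B^{-2}+\frac{3\Gamma}{B}+B^{19}\sum_{j\le t}(u_j+\rho)\big[\omega_j^t(1+G^*(j-1))+R_j^t\big]. \tag{4.14}$$

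Define $\Phi_0^t=n^3$ and
$$\Phi_{r+1}^t=B^{19}\sum_{j\le t}(u_j+\rho)\big[\omega_j^t(2+\Phi_r^{j-1})+R_j^t\big].$$
Always $G^*(t)\le n^3$, so induction on $r$ using (4.14) gives
$$G^*(t)\le B^{-2}+3\Gamma/B+(1+\Gamma)\Phi_r^t .$$
In particular, if $\Phi_r^{t_1}<B^{-2}$, then $\Gamma\le3B^{-2}$ and $I$ is quiet.

The polynomial $\Phi_r^t$ is multilinear, because the bracket multiplying $u_j+\rho$ involves only earlier vertices. On the event of Lemma 4.1, the maximum size $\bar\Phi_r$ over $t$ satisfies $\bar\Phi_{r+1}\le B^{-79}(1+\bar\Phi_r)$. So $\bar\Phi_r\le B^{-70}$ for some constant $r$.

For this $r$, expand
$$B^2\Phi_r^{t_1}=\sum_{\tau,S}u_S\,w_{\tau,S}(M_\tau),$$
where $\tau$ records the cuts used by each term. The sets $\tau,S$ have bounded size, and the coefficients are polynomially bounded. They are defined from the transition probabilities $T$ alone. Both items follow. ∎

## 5. Induction on the Length of the Stream

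We prove $\mathcal D(\ell)$ using a procedure that exists only in the analysis. It sees $u$ and the data, and it does not alter the program's execution. It maintains a partition of the rows into *pieces*, together with the advice $g$ revealed so far. The current prior $\pi^g$ is the posterior given that advice and the values fixed so far.

**Refine$_\ell(I,r,\tau)$**, for $|I|\le B^\ell$ and $r$ passes:

- If $\ell=0$, fix the vertex of the single row at its true value and expose the row. No pairs remain in it.
- If $\ell\ge1$, cut $I$ into at most $B+|\tau|$ pieces of at most $B^{\ell-1}$ rows, using all cuts in $\tau$. For $r'=1,\dots,r$, visit the current pieces $H$ from left to right and run Step$(H,r')$.

**Step$(H,r')$:**

1. Expose the rows of $H$ using Lemma 3.2.
2. If $H$ is quiet for the first $r'$ passes, return.
3. Otherwise take the weights of Lemma 4.2 for $H$. Draw $(\tau',S)$ with probability proportional to $u_Sw_{\tau',S}$, and fix $S$ to one.
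4. Replace $H$ by the pieces produced by Refine$_{\ell-1}(H,r',\tau')$.

A call *aborts* if an exposure fails, if the sum of weights in item 3 is below one, or if a recursive call aborts. It also aborts when the $D$-th of its own recursive calls returns, where $D$ is a constant chosen below.

Exposing $H$ reveals no data from other pieces. A piece therefore keeps its residual law given $u$, and its bound (4.3), until we next visit it.

**Proposition 5.1.** *For all $\ell,K,E$, the constants in the procedure can be chosen so that the following holds. On every $K$-bounded instance and every program, with $|\tau|\le K$, Refine$_\ell$ draws $O(1)$ witnesses, fixes $O(1)$ vertices, and aborts with $P$-probability at most $n^{-E}$. Moreover, $\mathcal D(\ell)$ holds.*

*Proof.* We use induction on $\ell$. For $\ell\ge1$, Lemma 4.2 is available at scale $\ell-1$.

*Bookkeeping.* Whatever constants we choose, there are $O(1)$ calls in total. Hence there are $O(B)$ pieces and at most $B^3$ steps, and each row is exposed $O(p)$ times. Each pair touching a fixed vertex is revealed at most once. By Lemma 3.2, all instances that occur are $O(1)$-bounded.

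A *script* $\sigma$ records the decisions so far: which steps were not quiet, which witnesses were drawn, and which values were fixed. There are polynomially many scripts. For a fixed script, we may generate all advice before the residual data. The event that the procedure follows the script is then a restriction of this probability space.

*The weight of a script.* Consider a script that ends at the end of the call, or when one of its own recursive calls returns. Let $\Pi$ consist of the states at the current cuts, up to the pass and position reached. Every piece is quiet for the passes over it that appear in $\Pi$.

Let $J$ be the set of vertices that the script has fixed to one, and let $w_\sigma$ be the product of its witness weights. Since witness cuts are kept, $w_\sigma$ is a function of $(g,\Pi)$. Set it to zero if an exposure failed. Then
$$P(\sigma,u,g,\Pi)\le O(1)\,\rho^{|J|}\,w_\sigma(g,\Pi)\,Q(g,\Pi)\,\pi^g(u). \tag{5.1}$$
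Indeed, the exposures contribute $O(1)$ in total by Lemma 3.2(1), and each vertex fixed to one contributes $O(\rho)$. Each witness is drawn with probability at most its weight. Finally, the product structure and (4.3) give a factor $e^{1/B}$ per piece.

To sum (5.1), draw null data once and generate the null advice along all scripts. At each step, the witness branches have total weight $\sum\rho^{|S|}w_{\tau',S}\le B^{-60}$, by restriction and Lemma 4.2(1). The exceptions contribute negligible mass, since there are polynomially many scripts and the weights are polynomially bounded. A call with $\ell=0$ contributes a factor at most $1+\rho$. Each witness has at most $B^3$ possible positions. Apart from the negligible mass, we conclude that, for every value of the null data,
$$\text{the scripts with at least }i\text{ witnesses have total weight }O(B^{-57i}). \tag{5.2}$$
Here the sum is over complete scripts, or over scripts ending at the $D$-th return.

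*Aborting.* Choose $D$ with $B^D\ge n^{E+1}$. By (5.1) and (5.2), the $D$-th recursive call returns with probability $O(n^{-E-1})$. Failed exposures have negligible probability.

It remains to bound failures within a step. Fix a script up to Step$(H,r')$, and condition on the advice after exposing $H$. All other pieces are quiet for the passes that precede the end of pass $r'$ over $H$.

Consider any event determined by $u$, the rows of $H$, the states entering $H$ in these $r'$ passes, and fresh randomness. By (4.3) and the product structure, the probability that it occurs while the other pieces are quiet is at most $O(1)$ times its probability when *the other pieces have their null law*. In that experiment we can fix the other pieces and obtain a program on $H$.

Thus Lemma 4.2(2) and Lemma 3.2(3) bound the probability that item 3 has too little weight. After a witness has been appended to the script, the same comparison and the induction hypothesis bound the probability that the recursive call aborts. Both bounds can be made $n^{-E'}$ for any constant $E'$.

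We choose these exponents in order. Suppose the parameters for the first $i<D$ recursive calls have been chosen. They bound the number of scripts before the next call by some $n^{K_i}$. Choose the exponent for the next exposures and witnesses large enough for a union bound over these scripts. This determines the number of possible next witnesses. Then choose the exponent of the next recursive call large enough for a union bound over those too. No choice depends on a later one, and the total abort probability is at most $n^{-E}$.

*Domination.* Run the procedure for all passes, with error exponent $E+1$. Sum (5.1) over complete scripts and over all variables except $(u,M_\tau)$. By (5.2) with $i=0$, the total coefficient at $M_\tau$ is $O(1)Q(M_\tau)$, apart from negligible mass. Every $\pi^g$ is $O(1)$-simple. This is $\mathcal D(\ell)$. ∎

## 6. Lower Bounds for Planted Cliques and Bicliques

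**Theorem 6.1.** *Assume (2.1), and let $\rho=k/N$ with $N\le n$. Plant a clique on a uniform $k$-subset of $[N]$, together with each later vertex independently with probability $\rho$. Every $p$-pass, $s$-bit vertex-arrival algorithm distinguishes this graph from $G(n,1/2)$ with advantage $O(1/B)$.*

*Proof.* Start with the prior in which all vertices are independent with probability $\rho$, and choose a constant $\ell$ with $B^\ell\ge n$. Run a single Step$([n],p)$, using Lemma 4.2 at scale $\ell$ and Refine$_\ell$ for its recursive call. As in Proposition 5.1, we can make the abort probability at most $n^{-3}$.

The quiet script has one exposure and no fixed vertices, so its factor in (5.1) is $(1+B^{-30})e^{1/B}$. All other scripts contain a witness, and (5.2) applies to them. Writing $z$ for the final state, we get
$$P(u,z)\le Q(z)\big[(1+2/B)\,\nu_z(u)+B^{-1}\nu'_z(u)\big]\quad\text{up to mass }n^{-2}. \tag{6.1}$$
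Here $\nu_z$ is a mixture of product measures with odds at most $3\rho$, and $\nu_z'$ is a mixture of $O(1)$-simple measures.

We now condition on the event $\mathcal K$ that $\sum_{i\le N}u_i=k$. Put $b_k=k^ke^{-k}/k!=\Theta((k+1)^{-1/2})$. Then
$$\pi(\mathcal K)=\binom Nk\rho^k(1-\rho)^{N-k}\ge(1-k^2/N)\,b_k .$$
For a product measure with odds $o_i=O(\rho)$ and no fixed vertices, put $\Sigma=\sum_{i\le N}o_i$. Its probability of $\mathcal K$ is at most
$$\frac{\Sigma^k}{k!}\prod_{i\le N}(1+o_i)^{-1}\le\frac{\Sigma^ke^{-\Sigma}}{k!}\,e^{O(n\rho^2)}\le b_k\,e^{O(n\rho^2)} .$$
With $O(1)$ fixed vertices, the same calculation gives $O(b_k)$.

Since $k^2/N\le n\rho^2\le B^{-100}$, inequality (6.1) yields
$$P(z\mid\mathcal K)\le(1+O(1/B))\,Q(z)\quad\text{up to mass }O(1/n).$$
The two laws of $z$ are therefore within total variation distance $O(1/B)$. ∎

*Proof of Theorem 1.1.* Take $N=n$ and $\beta=\varepsilon/200$. Then $p\le B$ and
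$$(ps+n)\rho^2\le n^{-199\varepsilon/200}+n^{-2\varepsilon}\le B^{-100},$$
so Theorem 6.1 applies. ∎

In the *distributional planted biclique* problem [FGR+17], we receive $m$ independent samples from $\{0,1\}^N$. Under the null they are uniform. Under the alternative there is a hidden uniform $k$-set $S$, and each sample, with probability $k/N$, has its coordinates in $S$ set to one.

**Corollary 6.2.** *Fix $\varepsilon\in(0,1/2)$, let $k\le N^{1/2-\varepsilon}$, and put $q=N/k$. An algorithm with at most $q^{2-\varepsilon}$ samples, $q^{2-\varepsilon}$ bits and $q^{\varepsilon/400}$ passes has advantage $o(1)$.*

*Proof.* In Theorem 6.1 take $n=N+m$, and use the adjacency vectors of the last $m$ vertices to $[N]$ as samples. Since $N\le q^{2-\varepsilon}$, we have $q\le n\le2q^{2-\varepsilon}$. Thus (2.1) holds with $\beta=\varepsilon/400$. ∎

For $k\ge C\log N$, both exponents are optimal. With $\widetilde O(q)$ samples, one can store $\widetilde O(q)$ coordinates of each and search for a biclique, using $\widetilde O(q^2)$ bits. With $\widetilde O(q^2)$ samples, one can instead count the ones in $\widetilde O(q)$ coordinates, using only $\widetilde O(q)$ bits.

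**Corollary 6.3.** *For $1\le\alpha\le n^{1/2-\Omega(1)}$, every vertex-arrival algorithm that $\alpha$-approximates the clique number or the independence number in $n^{o(1)}$ passes, with probability at least $2/3$, uses $n^{2-o(1)}/\alpha^2$ bits.*

*Proof.* With high probability, $G(n,1/2)$ has clique number at most $3\log_2n$. So the algorithm detects a planted clique of size $\lceil4\alpha\log_2n\rceil$. Apply Theorem 1.1 with arbitrarily small $\varepsilon$. For independent sets, complement each row as it arrives. ∎

## 7. Conclusion

For $k\le n^{1/2-\Omega(1)}$, storing a small random subgraph is essentially the most memory-efficient way to detect a planted clique with subpolynomially many passes. The square-root threshold is therefore an unconditional phase transition for streaming memory.

Three questions remain. Our proof allows only a small polynomial number of passes, and it is natural to conjecture $ps=\widetilde\Omega(n^2/k^2)$ for all $p$. It does not cover $k=\sqrt n/\mathrm{polylog}(n)$. Finally, it uses the fact that a vertex's membership in the clique is fresh when its row arrives, so uniformly random edge orders need a further idea.

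## References

- [BBH18] M. Brennan, G. Bresler, W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT 2018.
- [BGL+24] M. Braverman, S. Garg, Q. Li, S. Wang, D. Woodruff, J. Zhang. A new information complexity measure for multi-pass streaming with applications. STOC 2024.
- [BGW20] M. Braverman, S. Garg, D. Woodruff. The coin problem with applications to data streams. FOCS 2020.
- [BT19] B. Bercu, T. Touati. New insights on concentration inequalities for self-normalized martingales. Electron. Commun. Probab. 24, 2019.
- [CDK19] G. Cormode, J. Dark, C. Konrad. Independent sets in vertex-arrival streams. ICALP 2019.
- [CG19] L. Chen, O. Grossman. Broadcast congested clique: planted cliques and pseudorandom generators. PODC 2019.
- [DM15] Y. Deshpande, A. Montanari. Finding hidden cliques of size $\sqrt{N/e}$ in nearly linear time. Found. Comput. Math. 15, 2015.
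- [FGR+17] V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala, Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. J. ACM 64, 2017.
- [GHPS26] S. Garg, J. Hastings, C. Pabbaraju, V. Sharan. A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770.
- [HSSW12] M. Halldórsson, X. Sun, M. Szegedy, C. Wang. Streaming and communication complexity of clique approximation. ICALP 2012.
- [KV00] J. H. Kim, V. Vu. Concentration of multivariate polynomials and its applications. Combinatorica 20, 2000.
- [Leh13] J. Lehec. Representation formula for the entropy and functional inequalities. Ann. Inst. Henri Poincaré Probab. Stat. 49, 2013.
- [OD14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Rio09] E. Rio. Moment inequalities for sums of dependent random variables under projective conditions. J. Theoret. Probab. 22, 2009.
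- [RS19] M. Rácz, B. Schiffer. Finding a planted clique by adaptive probing. arXiv:1903.12050.
- [RWYZ21] C. Rashtchian, D. Woodruff, P. Ye, H. Zhu. Average-case communication complexity of statistical problems. arXiv:2107.01335.
- [Sun24] J. Sundaresan. Optimal communication complexity of chained index. arXiv:2404.07026.
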